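# The $\mathcal L$-invariant in weight two is non-zero with at most one exception

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a newform of weight two, with trivial character and level exactly divisible by $p$, is determined up to quadratic twist by its $\mathcal L$-invariant. Hence, for each $p$, Greenberg's non-vanishing conjecture holds for these forms in all levels and for all Hecke fields, with the possible exception of a single twist class.

**Table of contents**

Introduction

§1. Algebraic points on $p$-adic leaves
1.1. The main estimate. 1.2. Interpolation. 1.3. The determinant.

§2. Abelian varieties with toric reduction
2.1. The operator $\mathcal L_A$. 2.2. A degenerating family. 2.3. The foliation. 2.4. Isogenies and plaques. 2.5. Lattices. 2.6. End of the proof.

§3. Modular forms

## Introduction

**0.1.** Fix a prime $p$ and an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. Let $\mathcal N_p$ be the set of normalized newforms of weight two and trivial character whose level is exactly divisible by $p$. Their coefficients are viewed in $\overline{\mathbb Q}$, so distinct Galois conjugates are distinct elements of $\mathcal N_p$.

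Mazur, Tate and Teitelbaum [MTT] attached to $f\in\mathcal N_p$ a number $\mathcal L(f)\in\overline{\mathbb Q}_p$. It is the basic example of the invariants of Greenberg [G] and Benois [Ben]. When $a_p(f)=1$, the $p$-adic $L$-function has a trivial zero at $s=1$. For $p\geqslant5$, Greenberg and Stevens [GS] proved that
$$L_p'(f,1)=\mathcal L(f)\,\frac{L(f,1)}{\Omega_f}.\tag{1}$$

Greenberg's conjecture, as stated in [Ben, 2.2.1], has two parts: a formula of this kind, and the assertion $\mathcal L\neq0$. The second part is what determines the order of the zero. For $f$ with rational coefficients it follows from the transcendence of the Tate period, proved by Barré-Sirieix, Diaz, Gramain and Philibert [BDGP].

For other Hecke fields, $\mathcal L(f)$ is a linear form, with algebraic coefficients, in the logarithms of the $p$-adic periods of an abelian variety. We know of no published general non-vanishing theorem for such forms. The algebraic independence of $p$-adic logarithms, whose announcement is reported in [Fe], concerns logarithms of algebraic numbers. It does not apply here and is not used.

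**Theorem A.** *Let $f,g\in\mathcal N_p$. Then $\mathcal L(f)=\mathcal L(g)$ if and only if $g$ is the twist of $f$ by a character of order at most $2$.*

**Theorem B.** *The forms $f\in\mathcal N_p$ with $\mathcal L(f)=0$ make up at most one class under quadratic twist. Such a form satisfies $a_\ell(f)^2\in\mathbb Q_p$ for almost all primes $\ell$.*

We are not able to exclude this last class, so the conjecture is not completely settled. The method says nothing about weights greater than two.

**0.2.** For elliptic curves, Theorem A reduces to an elementary property of Tate curves (compare [Se, Appendix to Chapter IV]). In higher dimension no local argument can work, because over $\overline{\mathbb Q}_p$ the $\mathcal L$-invariants at the different embeddings of the coefficient field can be prescribed independently. For a similar reason, Raskind's $p$-adic analogue of Tate's isogeny theorem fails over $p$-adic fields [GL]. Our proof is by transcendence.

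In §1 we consider an algebraic foliation and a Galois-stable set of algebraic points of small height. We show that, on average, few of these points lie on the same $p$-adic piece of a leaf. Transcendence methods for algebraic foliations are due to Bost [Bo], and related counting theorems to Binyamini [Bi]. We use Laurent's interpolation determinants [La] together with an interpolation theorem for weighted jets. This combination also occurs in the proof that $\pi$ has irrationality exponent $2$ [OA].

In §2 we take two abelian varieties $A,A'$ with real multiplication which share one $\mathcal L$-invariant. We use the varieties isogenous to $A^m\times A'^m$ to contradict §1 on a Hilbert–Siegel modular variety. The isogenies are organized by a Clifford algebra, as in the construction of Kuga and Satake [KS]. For a large parameter $N$ and an auxiliary dimension $n$, we get about $N^{4n}$ classes of lattices, but the coincidence of $\mathcal L$-invariants puts them on only about $N^{3n}$ leaves. Theorems A and B are deduced in §3.

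## §1. Algebraic points on $p$-adic leaves

### 1.1. The main estimate

**1.1.1.** Fix also an embedding $\overline{\mathbb Q}\subset\mathbb C$. Write $h$ for the absolute logarithmic height and $|\cdot|$ for the $p$-adic absolute value. In this paragraph the following data are fixed:

- a number field $K\subset\overline{\mathbb Q}$;
- a smooth locally closed subvariety $X\subset\mathbb A^r_K$ of pure dimension $e$, with coordinates $x_1,\dots,x_r$;
- an involutive subbundle $\mathcal F\subset T_X$ of rank $d$, with $0<d<e$;
- a nowhere vanishing section $\mu$ of $(\Omega^e_X)^{\otimes4}$, and a real number $c_0>0$.

The letters $C,c$ denote positive constants depending only on these data. They may change from line to line.

A point of $X(\overline{\mathbb Q})$ is called *free* if no algebraic curve of $X_{\mathbb C}$ through it is tangent to $\mathcal F$.

**Definition.** Let $E\supset K$ be a finite extension of $\mathbb Q_p$. Put $R=O_E[[t',t'']]$, where $t'=(t_1,\dots,t_d)$ and $t''=(t_{d+1},\dots,t_e)$. A *chart* is a $K$-morphism $\Phi:\operatorname{Spec}R[1/p]\to X$ with the following properties, where differentials of $R$ are continuous differentials.

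**P1)** $\Phi^*x_i\in R$ for all $i$.

**P2)** $\Phi^*\mu=j\,(dt_1\wedge\dots\wedge dt_e)^{\otimes 4}$, where $|j|\geqslant c_0$ on the open unit polydisc.

**P3)** The $1$-forms which annihilate $\mathcal F$ pull back to combinations of the $dt''$.

The *plaque* of $\Phi$ is the set of points $\Phi(a,0)$ with $a\in\overline{\mathbb Q}_p^{\,d}$ and $|a|\leqslant|p|$.

**Theorem 1.1.2.** *Let $\mathcal P\subset X(\overline{\mathbb Q})$ be a set of $P\geqslant1$ free points, stable under $\operatorname{Gal}(\overline{\mathbb Q}/K)$, of height at most $h_0$, where $h_0\geqslant1$. If $\mathcal P$ is contained in a union of $\nu$ plaques, then*
$$P\leqslant C\,\nu\,(h_0+\log P)^d.$$

**1.1.3. Local coordinates.** Let $\overline X$ be the closure of $X$ in $\mathbb P^r$. Cover $X$ by finitely many open sets $U=\overline X\cap\mathbb A^r\cap\{q\ne0\}$, with $q\in K[x_1,\dots,x_r]$, having the following property. One can select $e$ of the coordinates, written $(s,y)=(s_1,\dots,s_d,y_1,\dots,y_{e-d})$, such that:

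- the $ds_i$ form a basis of $\mathcal F^*$ on $U$;
- there are $r-e$ polynomials vanishing on $X$ whose Jacobian with respect to the remaining coordinates is invertible on $U$.

To $x\in\mathcal P$ we assign the first $U$ containing it, and we center $(s,y)$ at $x$. The formal leaf through $x$ is a graph $y=\varphi(s)$.

For an integer $\tau\geqslant2$, let $\varphi_{<\tau}$ be the part of $\varphi$ of degree less than $\tau$. Put
$$u=y-\varphi_{<\tau}(s),\qquad \mathfrak a_x=(u)+(s)^\tau\subset\mathcal O_{X,x}.$$
After completion, $\mathfrak a_x$ is the sum of the ideal of the leaf and $\mathfrak m_x^\tau$. The monomials $s^\alpha u^\beta$ with $|\alpha|+\tau|\beta|<k\tau$ form a basis of $\mathcal O_{X,x}/\mathfrak a_x^k$.

### 1.2. Interpolation

In this section we work over $\mathbb C$. If $b$ is a branch of a curve at $x\in\mathcal P$, let $m(b)$ be its multiplicity. Let $\kappa(b)$ be the order of vanishing on $b$ of the ideal of the leaf through $x$.

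**Lemma 1.2.1.** *If $b$ is a branch of an irreducible curve $Y\subset\overline X$ of degree $\delta$, then $\kappa(b)\leqslant C\delta^2$.*

*Proof.* On $U$, the annihilator of $\mathcal F$ is generated by finitely many fixed forms, whose coefficients are polynomials in the $x_i$ and $1/q$. Since $x$ is free, one of them, say $\omega$, is non-zero on $Y$. The normalization of $Y$ has genus at most $\delta^2$, and $\omega$ has at most $C\delta$ poles on it, counted with multiplicity. Hence $\operatorname{ord}_b\omega\leqslant C\delta^2$.

Near $x$, choose holomorphic first integrals $v_1,\dots,v_{e-d}$ of $\mathcal F$ which generate the ideal of the leaf. Then $\omega$ is a holomorphic combination of the $dv_i$. So $\operatorname{ord}_b\omega\geqslant\kappa(b)-1$. $\square$

**Lemma 1.2.2.** *Let $Z\subset\overline X\cap\mathbb A^r$ be an irreducible closed subvariety of dimension $j\geqslant1$ and degree $\delta$. Let $\pi:Z\to\mathbb A^j$ be a finite linear projection, and let $x\in\mathcal P\cap Z$. There is a convergent power series $n_x$ at $\pi(x)$, of order at most $C\delta^3$, such that*
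$$\operatorname{ord}_b(n_x\circ\pi)\geqslant\kappa(b)$$
*for every branch $b$ at $x$ of a curve in $Z$.*

*Proof.* A small neighbourhood of $x$ in $Z$ is a branched covering of a ball around $\pi(x)$, with at most $\delta$ sheets and with $x$ as the only point above $\pi(x)$.

Take a line through $\pi(x)$ which is not contained in the branch locus. Near $x$, its preimage consists of at most $\delta$ branches $b'$ of curves of degree at most $\delta$. Choose a linear combination $v$ of the $v_i$ such that $\operatorname{ord}_{b'}v=\kappa(b')$ for all of them.

Let $n_x$ be the norm of $v$, that is, the product of its values on the sheets. Its order along the line is $\sum\kappa(b')$, which is at most $C\delta^3$ by Lemma 1.2.1. Since $v$ is bounded near $x$, we have $n_x\circ\pi=O(v)$ there. This gives the stated inequality. $\square$

**Proposition 1.2.3.** *There is an integer $\tau$ with $2P\leqslant\tau\leqslant(2P)^C$ such that, for all large $k$, the polynomials of degree at most $k\tau$ map onto $\bigoplus_{x\in\mathcal P}\mathcal O_{X,x}/\mathfrak a_x^k$.*

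*Proof.* 1) We first choose $\tau$ so that every irreducible curve $Y\subset\overline X$ satisfies
$$\sum_b\min\{\kappa(b),\tau m(b)\}\leqslant\frac\tau2\deg Y,\tag{2}$$
where $b$ runs over the branches of $Y$ at the points of $\mathcal P$. If (2) fails for $Y$, then for every $0<T\leqslant\tau$
$$\sum_b\min\{\kappa(b),Tm(b)\}>\frac T2\deg Y.\tag{3}$$

Let $Z,j,\delta,\pi$ be as in Lemma 1.2.2, with $Z\supset Y\cap\mathbb A^r$. We look for a polynomial $G\neq0$ on $\mathbb A^j$, of degree at most $T/2$, which belongs to $(n_x)+\mathfrak m_{\pi(x)}^T$ for each $x\in\mathcal P\cap Z$. There are at least $(T/2)^j/j!$ unknowns and at most $CP\delta^3T^{j-1}$ linear conditions. So $G$ exists for some even integer $T\leqslant CP\delta^3$.

The order of $G\circ\pi$ on $b$ is at least $\min\{\kappa(b),Tm(b)\}$. If $T\leqslant\tau$, then (3) and Bézout's theorem show that $G\circ\pi$ vanishes on $Y$. Thus $Y$ lies in an irreducible variety of dimension $j-1$ and degree at most $\delta T$.

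Start with a component of $\overline X$ containing $Y$, and repeat this step. After $e$ steps $Y$ lies in a variety of dimension $0$, which is absurd. All the integers $T$ used are at most $(2P)^C$, with $C$ independent of $Y$ and $\tau$. Hence (2) holds for some $\tau$ of the stated size.

2) Blow up $\overline X$ along the ideal sheaf $\mathcal I$ defined by the $\mathfrak a_x$. Let $\Sigma$ be the exceptional Cartier divisor and $H$ the pull-back of a hyperplane. The left side of (2) is the degree of $\Sigma$ on the strict transform of $Y$, and $-\Sigma$ is relatively ample. Hence $(\tau/2)H-\Sigma$ is nef.

Since $aH-\Sigma$ is ample for large $a$, the divisor $\tau H-\Sigma$ is ample. By Serre vanishing and [Laz, Lemma 5.4.24],
$$H^1(\overline X,\mathcal I^k(k\tau))=0\qquad\text{for large }k.$$
For large $k$, every section of $\mathcal O_{\overline X}(k\tau)$ also extends to $\mathbb P^r$. The proposition follows. $\square$

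### 1.3. The determinant

**1.3.1.** Fix $\tau$ as in Proposition 1.2.3, take $k$ large, and put $T=k\tau$. Form the following matrix.

- The columns are indexed by the monomials in $x_1,\dots,x_r$ of degree at most $T$.
- The rows are indexed by the triples $(x,\alpha,\beta)$ with $x\in\mathcal P$ and $|\alpha|+\tau|\beta|<T$.
- An entry is the coefficient of $s^\alpha u^\beta$ in the expansion of the monomial at $x$.

The number $\rho$ of rows satisfies
$$cPT^dk^{e-d}\leqslant\rho\leqslant PT^e.\tag{4}$$
By Proposition 1.2.3 there is a minor $\Delta\ne0$ of size $\rho$. The Galois group permutes the rows, so $\Delta^2\in K$.

Let $K'/K$ be a finite Galois extension over which the points of $\mathcal P$ are defined. Normalize the absolute value at a place $w$ of $K'$ to extend the usual one on $\mathbb Q$, and put $n_w=[K'_w:\mathbb Q_w]/[K':\mathbb Q]$. Define
$$\|x\|_w=\max\{1,|x_i(x)|_w,|q(x)|_w^{-1}\}.$$
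Put $\epsilon_w=\ell^{1/(\ell-1)}$ if $w$ divides a prime $\ell\leqslant\tau$, and $\epsilon_w=1$ otherwise.

**Lemma 1.3.2.** *There are constants $c_w\geqslant1$, depending only on the fixed data and on the place of $\mathbb Q$ below $w$, and almost all equal to $1$, with the following property. Put*
$$B_w(x)=\epsilon_w\,(c_w\|x\|_w)^C.$$
*Then the expansions of the functions $x_i-x_i(x)$ in $(s,u)$ converge and are bounded by $1$ on the open $w$-adic polydisc of radius $B_w(x)^{-1}$. Moreover*
$$\sum_wn_w\log B_w(x)\leqslant C(h_0+\log\tau).\tag{5}$$

*Proof.* Let $\xi$ be the vector of increments of the coordinates other than $(s,y)$. Multiplying the equations of 1.1.3 by the inverse of their Jacobian matrix at $x$, we get
$$\xi=\Psi(s,y,\xi).$$
Here $\Psi$ is polynomial, with no constant term and no term linear in $\xi$ alone. Its coefficients are fixed polynomials in the $x_i(x)$ and $1/q(x)$. If they are bounded by $A\geqslant1$, iteration gives a solution bounded by $1$ on the polydisc of radius $A^{-2}$, or $cA^{-2}$ if $w$ is archimedean.

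Next, the coefficient $\varphi_\alpha$ of $\varphi$ is $(\partial^\alpha y)(x)/\alpha!$, where the $\partial_i$ are the sections of $\mathcal F$ dual to the $ds_i$. These derivations send the $x_i$ and $1/q$ to fixed polynomials in the same functions. By induction, for $|\alpha|\geqslant1$,
$$|(\partial^\alpha y)(x)|_w\leqslant(c_w\|x\|_w)^{C|\alpha|},$$
with an extra factor $|\alpha|!$ at archimedean places. At finite places $|\alpha!|_w^{-1}\leqslant\epsilon_w^{|\alpha|}$ for $|\alpha|<\tau$. Hence
$$|\varphi_\alpha|_w\leqslant\bigl(\epsilon_w(c_w\|x\|_w)^C\bigr)^{|\alpha|}\qquad(1\leqslant|\alpha|<\tau).$$
Substituting $y=\varphi_{<\tau}(s)+u$ and enlarging the constants proves the first assertion. The second follows from $\sum_{\ell\leqslant\tau}(\log\ell)/(\ell-1)\leqslant C\log\tau$. $\square$

**1.3.3. Proof of Theorem 1.1.2.** *Lower bound.* By Cauchy's inequalities, the entries of a row attached to $x$ are at most $B_w(x)^{2T}$ at $w$. Let $v$ be the place of $K$ defined by $|\cdot|$. Since $\Delta^2\in K$, we have $|\Delta|_w=|\Delta|$ for all $w\mid v$. These places have total weight at least $1/[K:\mathbb Q]$. The product formula, (4) and (5) give
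$$\log|\Delta|\geqslant-C\rho T(h_0+\log\tau).\tag{6}$$

*Upper bound.* Write $B(x)$ and $\|x\|$ for the quantities at the place $|\cdot|$. Since $\mathcal P$ is Galois-stable, $\sum_x\log B_w(x)$ is the same for all $w\mid v$. So (5) gives
$$\sum_{x\in\mathcal P}\log B(x)\leqslant CP(h_0+\log\tau).\tag{7}$$

Write $x=\Phi(a,0)$, where $\Phi$ is one of the $\nu$ charts. By P1), the map $t\mapsto(s,y)$ has integral Taylor coefficients at $(a,0)$. The function $\mu/(ds\wedge dy)^{\otimes4}$ is regular on $U$. Hence, by P2), the Jacobian determinant $J$ of this map at $(a,0)$ satisfies $|J|\geqslant c\|x\|^{-C}$.

By the inverse function theorem, $t-(a,0)$ is a power series in $(s,y)$, bounded by $|p|$ on the polydisc of radius $|p||J|^2$. After enlarging the constants in $B(x)$, the $t_i$ are therefore power series in $(s,u)$, bounded by $|p|$ on the polydisc of radius $B(x)^{-1}$. By P3), the $t''$ vanish on the formal leaf, so they belong to the completion of $\mathfrak a_x$.

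For a monomial $G$ write
$$\Phi^*G=\sum_{\lambda,\eta}c_{\Phi,\lambda,\eta}(G)\,t'^{\lambda}t''^{\eta},\qquad|c_{\Phi,\lambda,\eta}(G)|\leqslant1.$$
The terms with $|\eta|\geqslant k$ vanish modulo $\mathfrak a_x^k$. So each row attached to $x$ is a convergent linear combination of the vectors $c_{\Phi,\lambda,\eta}$ with $|\eta|<k$. The coefficient of $c_{\Phi,\lambda,\eta}$ has absolute value at most $B(x)^T|p|^{|\lambda|}$.

Expand $\Delta$ by multilinearity. A non-zero term involves $\rho$ distinct triples $(\Phi,\lambda,\eta)$. For an integer $A$, at most $\nu A^dk^{e-d}$ triples have $|\lambda|<A$. By (4), this number is at most $\rho/2$ for some $A\geqslant cT(P/\nu)^{1/d}$. With (7) we obtain
$$\log|\Delta|\leqslant C\rho T(h_0+\log\tau)-c\rho T(P/\nu)^{1/d}.$$
Comparison with (6) gives $(P/\nu)^{1/d}\leqslant C(h_0+\log\tau)$. Since $\tau\leqslant(2P)^C$, the theorem follows. $\square$

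## §2. Abelian varieties with toric reduction

### 2.1. The operator $\mathcal L_A$

**2.1.1.** Call an abelian variety $A$ over $\overline{\mathbb Q}$ or $\overline{\mathbb Q}_p$ *toric* if it acquires purely toric reduction over a finite extension of $\mathbb Q_p$. It is then the rigid analytic quotient of a torus $\Lambda\otimes\mathbb G_m$ by a lattice of periods $\Pi$. Homomorphisms between such varieties correspond to homomorphisms of tori which respect the periods [BL].

Normalize $v_p(p)=1$ and $\log_pp=0$. The valuation induces an isomorphism $\Pi_{\mathbb Q}\simeq\Lambda_{\mathbb Q}$, and we put
$$\mathcal L_A=\log_p\circ\,v_p^{-1}\in\operatorname{End}(\Lambda\otimes\overline{\mathbb Q}_p).$$

If $z\in\overline{\mathbb Q}_p^\times$ and the integer $a$ is sufficiently divisible, then $z^a=p^{av_p(z)}\exp(a\log_pz)$. So $\Pi$ is commensurable with the group of elements $p^y\exp(\mathcal L_Ay)$, where $y\in a\Lambda$. Consequently, for toric $A$ and $A'$,
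$$\operatorname{Hom}(A,A')_{\mathbb Q}=\{u:\Lambda_{\mathbb Q}\to\Lambda'_{\mathbb Q}\mid u\mathcal L_A=\mathcal L_{A'}u\}.\tag{8}$$

Suppose that $A$ has real multiplication by $F$. This means that $F\subset\operatorname{End}(A)_{\mathbb Q}$ is a totally real field of degree $\dim A$. Then $\Lambda_{\mathbb Q}$ is a line over $F$, and $\mathcal L_A\in F\otimes\overline{\mathbb Q}_p$. Write $\mathcal L(A,\sigma)$ for its component at $\sigma:F\to\overline{\mathbb Q}$.

**Theorem 2.1.2.** *Let $A,A'$ be toric abelian varieties over $\overline{\mathbb Q}$ with real multiplication by $F$. If $\mathcal L(A,\sigma_0)=\mathcal L(A',\sigma_0)$ for one embedding $\sigma_0$, then $A$ and $A'$ are $F$-linearly isogenous.*

By (8) it suffices to prove that $\mathcal L_A=\mathcal L_{A'}$. Until the end of §2 we assume that $\mathcal L_A\neq\mathcal L_{A'}$, and we let $\lambda$ be their common $\sigma_0$-component. In particular $g=[F:\mathbb Q]\geqslant2$.

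### 2.2. A degenerating family

**2.2.1.** Put $n=120$ and $m=2^n$. Let $W=F^m\oplus F^m$, with the standard scalar product $x\cdot y$, and let $\Lambda=O_F^{2m}$. With respect to this decomposition put
$$\varepsilon=\operatorname{diag}(1,-1),\qquad\mathcal L_*=\operatorname{diag}(\mathcal L_A,\mathcal L_{A'}).$$

Let $E/\mathbb Q_p$ be a finite extension containing the conjugates of $F$ and the components of $\mathcal L_*$. It will be enlarged when necessary. The symmetric matrices of size $2m$ over $F\otimes E$ form an $E$-space of dimension $e=gm(2m+1)$. Put $d=(g-1)m(2m+1)$.

Choose a basis $Z_1,\dots,Z_e$ of this space such that $Z_{d+1},\dots,Z_e$ span the $\sigma_0$-component and $Z_1,\dots,Z_d$ span the other components. After dividing it by a power of $p$, we may assume that all the matrices
$$\gamma^{-1}\mathcal L_*\gamma-\lambda,\qquad\gamma\in\mathrm O_{2m}(O_F\otimes\mathbb Z_p),\tag{9}$$
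have coordinates in $pO_E$. The $\sigma_0$-component of $\mathcal L_*$ is the scalar $\lambda$, so *the last $e-d$ coordinates of these matrices vanish*. This is the only use of the hypothesis of Theorem 2.1.2.

Put $R=O_E[[t_1,\dots,t_e]]$ and $\mathcal L_t=\lambda+\sum t_iZ_i$. For a positive integer $c_1$, let $Y$ be the dual of $\Lambda$ with respect to
$$b(x,y)=c_1^{-1}\operatorname{Tr}_{F/\mathbb Q}(x\cdot y).$$
Take $c_1$ so divisible that $Y\subset\Lambda$ and $\mathcal L_tY\subset p^2\Lambda\otimes R$. Define periods
$$q_t(y)=p^y\exp(\mathcal L_ty)\in\Lambda\otimes R[1/p]^\times,\qquad y\in Y.$$

The associated pairing $p^{b(y,y')}\exp b(\mathcal L_ty,y')$ is symmetric, and its valuation is positive definite. Mumford's construction [FC, Chapter III] gives a principally polarized abelian scheme $\mathcal B$ over $R[1/p]$, with a symmetric action of $O_F$. Its fibre at a point $t$ of the open unit polydisc is $(\Lambda\otimes\mathbb G_m)/q_t(Y)$.

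**2.2.2.** We use two standard properties of this construction [FC, III.7 and III.9].

*Torsion.* Fix a compatible system of roots of $p$. For $a$ prime to $p$, the group $\mathcal B[a]$ is generated by $\Lambda\otimes\mu_a$ and the points $p^{y/a}\exp(\mathcal L_ty/a)$ with $y\in Y$. It becomes constant after enlarging $E$. For a prime $\ell\ne p$, this identifies $V_\ell\mathcal B$ with $W\otimes_{\mathbb Q}\mathbb Q_\ell^2$. The Weil pairing is the product of $b$ and the alternating form on $\mathbb Q_\ell^2$.

*The Kodaira–Spencer map.* The module of invariant differentials is $\omega=Y\otimes R[1/p]$, and the Kodaira–Spencer map sends $y\otimes y'$ to $b(d\mathcal L_t\,y,y')$. It is therefore an isomorphism
$$\operatorname{Sym}^2_{F}\omega\xrightarrow{\ \sim\ }\bigoplus_iR[1/p]\,dt_i.\tag{10}$$
Its matrix is constant, and it sends the $\sigma_0$-component onto the span of $dt_{d+1},\dots,dt_e$.

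**2.2.3.** Fix $M\geqslant3$ prime to $p$, and give $\mathcal B$ the full level $M$ structure provided by 2.2.2. Let $B$ be the fibre at which $\mathcal L_t=\mathcal L_*$.

By (8), $B$ is $F$-linearly isogenous to $A^m\times A'^m$. So it has a model over a number field $K$. We take $K$ to contain the conjugates of $F$, and large enough that the polarization, the level structure and all endomorphisms of $B$ are defined over it.

### 2.3. The foliation

**2.3.1.** Let $\mathcal X/K$ be the moduli space of principally polarized abelian varieties of dimension $2mg$, with symmetric $O_F$-action and full level $M$ structure. It is smooth and quasi-projective, and
$$\Omega^1_{\mathcal X}=\bigoplus_\sigma\operatorname{Sym}^2\omega_\sigma,\qquad\Omega^e_{\mathcal X}\simeq(\det\omega)^{\otimes(2m+1)}.$$

Let $\mathcal F$ be the annihilator of $\operatorname{Sym}^2\omega_{\sigma_0}$. Each component of $\mathcal X(\mathbb C)$ is a quotient of a product of Siegel spaces indexed by the $\sigma$. The bundle $\mathcal F$ is tangent to the fibres of the projection to the factor $\sigma_0$. So it is involutive of rank $d$.

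**2.3.2.** Let $\Theta$ be the Siegel theta series of the lattice $E_8$. It has level one, weight $4$, integral Fourier coefficients and constant term $1$. Choose forms $f_0=\Theta^a,f_1,f_2,\dots$ of level one and weight $4a$, with integral Fourier coefficients, which embed the Satake compactification in a projective space [FC, V.2].

On a toric principally polarized variety, let $\eta$ be the generator of $\det\omega$ given by a basis of characters of the torus. The value of a modular form with respect to $\eta$ is its Fourier series evaluated at the periods [FC, V.1]. All non-constant monomials in this series have absolute value less than $1$. Hence
$$|\Theta/\eta^4|=1,\qquad|f_i/f_0|\leqslant1\qquad\text{at every toric point.}\tag{11}$$

Let $X\subset\mathcal X$ be the open set $\Theta\ne0$. Let $\mu$ be the section $\Theta^{2m+1}$ of $(\Omega^e_X)^{\otimes4}$.

The functions $f_i/f_0$ define a quasi-finite map on $X$. By Zariski's main theorem, we obtain an immersion $X\subset\mathbb A^r$ by adding finitely many functions integral over $K[f_i/f_0]$. After scaling, they are integral over $O_K[f_i/f_0]$. Then all coordinates have absolute value at most $1$ at toric points.

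By Faltings' comparison of heights ([Fa, §3], [FC, V.4]), the height of $x\in X(\overline{\mathbb Q})$ is bounded in terms of the stable Faltings height $h_{\mathrm F}$ of the corresponding variety:
$$h(x)\leqslant C\max\{1,h_{\mathrm F}(x)\}.\tag{12}$$

**Lemma 2.3.3.** *A point $x\in X(\overline{\mathbb Q})$ whose abelian variety is $F$-linearly isogenous to $A^m\times A'^m$ is free.*

*Proof.* Suppose that an irreducible curve through $x$ is tangent to $\mathcal F$. On its normalization consider the variation of Hodge structures $\mathbb V$ given by rational homology. Let $J_z=\sum_\sigma J_{z,\sigma}$ be the complex structure of the fibre at $z$. Tangency means that $J_{z,\sigma_0}$ is a flat section.

Let $\mathcal E$ be the $F$-space of global flat sections of $\operatorname{End}_F\mathbb V$. By the theorem of the fixed part [De, 4.1.2], it is a constant subvariation of Hodge structures. We have $J_{x,\sigma_0}\in\mathcal E\otimes_{\mathbb Q}\mathbb R$.

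Let $\mathfrak h$ be the $F$-span of the Lie algebra of the Hodge group at $x$. It is contained in $\mathfrak{sl}_F(H_1(A))\oplus\mathfrak{sl}_F(H_1(A'))$. A toric variety is not of CM type, so its Hodge group is reductive and non-commutative. Hence $\mathfrak h$ maps onto both factors. It is therefore either their sum or the graph of an isomorphism.

The intersection $\mathcal E\cap\mathfrak h$ is an $F$-ideal of $\mathfrak h$. Its real span contains $J_{x,\sigma_0}$, both of whose projections are non-zero. So $\mathfrak h\subset\mathcal E$.

In particular $J_x$ extends to a flat section, which is of type $(0,0)$ everywhere. It thus commutes with $J_z$. Then $J_xJ_z$ is an involution which depends continuously on $z$ and equals $-1$ at $x$. It follows that $J_z=J_x$ for all $z$. This is impossible on a curve in $\mathcal X$. $\square$

### 2.4. Isogenies and plaques

**2.4.1.** Fix a prime $\ell\nmid2pMc_1$ which splits completely in $F$, and a prime $\mathfrak l\mid\ell$ of $F$. By 2.2.2, the $\mathfrak l$-part of $V_\ell\mathcal B$ is the symplectic space
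$$V=W_{\mathfrak l}\otimes\mathbb Q_\ell^2=(\mathbb Q_\ell^2\oplus\mathbb Q_\ell^2)\otimes\mathbb Q_\ell^m.$$
The Tate module is its standard lattice $\mathcal M_0$.

For a self-dual lattice $\mathcal M\subset V$, let $\mathcal B_{\mathcal M}$ be the abelian scheme isogenous to $\mathcal B$ whose $\mathfrak l$-adic Tate module is $\mathcal M$ and whose other Tate modules are unchanged. It inherits a principal polarization, an action of $O_F$ and a level structure. After enlarging $E$, it defines a morphism
$$\Phi_{\mathcal M}:\operatorname{Spec}R[1/p]\to\mathcal X.$$
Let $x(\mathcal M)\in X(\overline{\mathbb Q})$ be the value of $\Phi_{\mathcal M}$ at the point where $\mathcal L_t=\mathcal L_*$.

**Lemma 2.4.2.** *Each $\Phi_{\mathcal M}$ is a chart of $X$, with a constant $c_0$ independent of $\mathcal M$.*

*Proof.* The maximal ideals of $R[1/p]$ correspond to the points of the open unit polydisc, and the fibres at these points are toric. By (11), $\Phi_{\mathcal M}$ takes values in $X$. The coordinates pull back to elements of $R[1/p]$ bounded by $1$, that is, to elements of $R$. This is P1).

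The quasi-isogeny $\mathcal B\to\mathcal B_{\mathcal M}$ respects the polarizations, so it identifies the Kodaira–Spencer maps. It changes $\eta$ only by a sign and a power of $\ell$. So P2) and P3) follow from (10) and (11). $\square$

Define
$$\Gamma^\sharp=\{\gamma\in\mathrm O_{2m}(O_F[1/\mathfrak l])\mid\gamma\equiv1\bmod M\}.$$
This group is torsion-free. It is discrete in $\mathrm O_{2m}(F_{\mathfrak l})$ because the scalar product is totally definite. Hence it acts freely on the lattices of $V$.

**Proposition 2.4.3.** *i) For $\gamma\in\Gamma^\sharp$, the point $x(\gamma\mathcal M)$ lies in the plaque of $\Phi_{\mathcal M}$.*

*ii) One has $x(\mathcal M)=x(\mathcal M')$ if and only if $\mathcal M'=\gamma\mathcal M$ for some $\gamma\in\Gamma^\sharp$ commuting with $\varepsilon$.*

*iii) An element $\varrho\in\operatorname{Gal}(\overline{\mathbb Q}/K)$ acts on $V=V_{\mathfrak l}B$ as $\operatorname{diag}(g_1,g_2)\otimes1$, where $g_1,g_2\in\mathrm{GL}_2(\mathbb Z_\ell)$ have the same determinant. Moreover $\varrho(x(\mathcal M))=x(\varrho\mathcal M)$.*

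*Proof.* i) By (9) there is a point $t=(a,0)$ with $|a|\leqslant|p|$ and $\mathcal L_t=\gamma^{-1}\mathcal L_*\gamma$. The quasi-isogeny of tori defined by $\gamma$ sends $p^y\exp(\mathcal L_ty)$ to $p^{\gamma y}\exp(\mathcal L_*\gamma y)$.

It therefore induces a quasi-isogeny $\mathcal B_t\to B$. This quasi-isogeny is an isomorphism away from $\mathfrak l$. It respects the polarization, the $O_F$-action and the level structure, and acts on $V$ as $\gamma\otimes1$. Thus $\Phi_{\mathcal M}(a,0)=x(\gamma\mathcal M)$.

ii) An equality $x(\mathcal M)=x(\mathcal M')$ amounts to a quasi-isogeny $B\to B$ with the same compatibilities which sends $\mathcal M$ to $\mathcal M'$. By (8), this is an element of $\Gamma^\sharp$ commuting with $\mathcal L_*$. Some component of $\mathcal L_A-\mathcal L_{A'}$ is non-zero. So a matrix over $F$ commutes with $\mathcal L_*$ if and only if it commutes with $\varepsilon$.

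iii) The Galois action commutes with $M_m(F)\times M_m(F)\subset\operatorname{End}(B)_{\mathbb Q}$. It preserves $\mathcal M_0$ and multiplies the Weil pairing by a scalar. This gives its form. The last assertion holds because $B$ and its structures are defined over $K$. $\square$

### 2.5. Lattices

We now construct a Galois-stable family of lattices which meets few orbits of $\Gamma^\sharp$. From here on, constants may depend on all the choices made so far, but not on the integer $N$ introduced below.

**2.5.1.** Choose symmetric integral matrices $e_1,\dots,e_n$ of size $m=2^n$ which anticommute and have square $1$. For example, take
$$e_j=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(j-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes1^{\otimes(n-j)}.$$
On $W$ put
$$\gamma_0=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\gamma_j=\begin{pmatrix}e_j&0\\0&-e_j\end{pmatrix}\quad(1\leqslant j\leqslant n).$$

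For $z\in M_2(\mathbb Q_\ell)$ let $\bar z$ be the adjugate matrix. Inside $\operatorname{End}(V)$ define
$$T=\left\{\begin{pmatrix}0&\bar z\\z&0\end{pmatrix}\otimes1\ \middle|\ z\in M_2(\mathbb Q_\ell)\right\},\qquad D=\bigoplus_{j=1}^n\mathbb Q_\ell\gamma_j,\qquad Q=T\oplus D.$$

Every element of $Q$ is self-adjoint for the symplectic form, and its square is a scalar. This scalar is the quadratic form $\det z+\sum d_j^2$, where the $d_j$ are the coordinates on $D$. Since $\dim Q$ is even, the Clifford algebra of $Q$ is simple. We obtain an embedding $\operatorname{Spin}(Q)\subset\operatorname{Sp}(V)$, and $\operatorname{Spin}(Q)$ acts on $Q$ by conjugation.

Let $T_0\simeq M_2(\mathbb Z_\ell)$ and $D_0$ be the standard lattices, and put $L_0=T_0\oplus D_0$. They are self-dual.

The matrix $\gamma_0$ is the element $z=1$ of $T$. Let $T'\subset T$ be the subspace $\operatorname{tr}z=0$, and put $D'=\mathbb Q_\ell\gamma_0\oplus D$. This gives a second orthogonal decomposition $Q=T'\oplus D'$. The spaces $D$ and $D'$ come from totally definite quadratic spaces over $F$ acting on $W$. Put
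$$\Gamma=\Gamma^\sharp\cap\operatorname{Spin}(D)(F),\qquad\Gamma'=\Gamma^\sharp\cap\operatorname{Spin}(D')(F).$$

The matrix $\gamma_0\varepsilon$ anticommutes with $\gamma_0,\dots,\gamma_n$, so it commutes with $\Gamma'$. Hence an element of $\Gamma'$ commutes with $\varepsilon$ if and only if it fixes $\gamma_0$, that is, if and only if it lies in $\Gamma$.

**2.5.2.** Let $\mathcal S$ be the orbit of $L_0$ under $\operatorname{Spin}(Q)(\mathbb Q_\ell)$. For $L=\gamma L_0\gamma^{-1}$ in $\mathcal S$ put
$$\mathcal M(L)=\gamma\mathcal M_0,\qquad x(L)=x(\mathcal M(L)).$$

This is well defined. Indeed, $\mathrm O(L_0)$ is generated by reflections in vectors of unit norm [OM, §92]. So a spin element stabilizing $L_0$ is a unit times a product of such vectors, and it preserves $\mathcal M_0$.

Conjugation by $\operatorname{diag}(g_1,g_2)\otimes1$, as in Proposition 2.4.3 iii), fixes $D$. It acts on $T$ by $z\mapsto g_2zg_1^{-1}$, and so preserves $T_0$. Thus the Galois group acts on $\mathcal S$, it commutes with $\Gamma$, and $L\mapsto x(L)$ is equivariant.

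By Proposition 2.4.3 ii) and the freeness of the action of $\Gamma^\sharp$,
$$\text{for }\gamma\in\Gamma',\qquad x(\gamma L)=x(L)\iff\gamma\in\Gamma.\tag{13}$$
Here and below, $\gamma L$ denotes the action by conjugation.

Let $N$ be a large power of $\ell$, and put
$$\mathcal S_N=\{L\in\mathcal S\mid L\supset NT_0\}.$$
This set is stable under $\Gamma$ and under the Galois group.

**Lemma 2.5.3.** *i) The set $\mathcal S_N$ meets at most $CN^{3n+75}$ orbits of $\Gamma'$.*

*ii) It consists of at most $N^C$ orbits of $\Gamma$, and $h(x(L))\leqslant C\log N$ for all $L\in\mathcal S_N$.*

*Proof.* Let $(T^*,D^*,\Gamma^*)$ be either $(T',D',\Gamma')$ or $(T,D,\Gamma)$. Put $i=\dim T^*$ and $T^*_0=T_0\cap T^*$.

Let $L\in\mathcal S_N$. Since $L$ is self-dual, $L\cap T^*$ and $L\cap D^*$ have isomorphic discriminant groups. These groups have order at most $N^{2i}$ and at most $i$ generators.

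All maximal integral lattices of $D^*$ are isometric [OM, §91], hence self-dual. So $L\cap D^*$ has index at most $N^i$ in a self-dual lattice of $D^*$. By finiteness of class numbers [Bor], $\Gamma^*$ has finitely many orbits on the self-dual lattices of $D^*$. After applying an element of $\Gamma^*$, we may assume that this self-dual lattice belongs to a fixed finite set. The condition $L\supset NT_0^*$ is preserved, because $\Gamma^*$ fixes $T^*$.

There are now at most $CN^{i\dim D^*}$ choices for $L\cap D^*$. The lattice $L$ lies between $NT_0^*\oplus(L\cap D^*)$ and its dual. The quotient of these two lattices has order at most $N^{4i}$ and at most $2i$ generators, so it has at most $N^{8i^2}$ subgroups. The number of orbits is therefore at most
$$CN^{i\dim D^*+8i^2}.$$
Taking $i=3$ and $i=4$ gives the two counts.

For $i=4$, the representative just found satisfies $N^CL\subset L_0$. Write it as $\gamma L_0$ with $\gamma\in\operatorname{Spin}(Q)(\mathbb Q_\ell)$. The morphism $\operatorname{Spin}(Q)\to\mathrm{SO}(Q)$ is finite, so the entries of $\gamma$ on $V$ are integral over its entries on $Q$. Their $\ell$-adic absolute values are thus at most $N^C$.

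Hence the variety at $x(L)$ is linked to $B$ by an isogeny of degree at most $N^C$. An isogeny changes the Faltings height by at most half the logarithm of its degree [Fa]. We conclude by (12). $\square$

**Lemma 2.5.4.** *The set $\mathcal S_N$ contains at least $cN^{4n-42}$ orbits of $\Gamma$.*

*Proof.* Consider the linear maps $j:T_0\to D_0$ which multiply the quadratic form by $-1$. They are the points of a smooth $\mathbb Z_\ell$-scheme of relative dimension $4n-10$, which has a point over $\mathbb F_\ell$. So they have at least $cN^{4n-10}$ distinct reductions modulo $N$.

For such a $j$, the lattices $I_\pm=\{z\pm j(z)\mid z\in T_0\}$ are isotropic, and $I_+\oplus I_-=T_0\oplus j(T_0)$. Let $D_j$ be the orthogonal complement of $j(T_0)$ in $D_0$. Put
$$L_j=N^{-1}I_+\oplus NI_-\oplus D_j.$$

This is the image of $L_0$ under a rotation whose spinor norm is the square $N^4$. It contains $NT_0$, so $L_j\in\mathcal S_N$. Since $NL_j+NL_0=I_++NL_0$, the lattice $L_j$ determines $j$ modulo $N$.

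One has $L_j\cap D=Nj(T_0)\oplus D_j\subset D_0$. Suppose that $\gamma\in\Gamma$ sends $L_j$ to some $L_{j'}$. Then $\gamma^{-1}D_0$ is a self-dual lattice containing $L_j\cap D$.

The discriminant group of $L_j\cap D$ is $(\mathbb Z/N^2)^4$, so there are at most $N^{32}$ such lattices. The stabilizer of $D_0$ in $\Gamma$ is finite, hence trivial. So each $\Gamma$-orbit contains at most $N^{32}$ of the $L_j$. $\square$

### 2.6. End of the proof

**2.6.1. Proof of Theorem 2.1.2.** Let $n_0$ be the number of $\Gamma$-orbits in $\mathcal S_N$. Let $n_1$ be the number of $\Gamma'$-orbits which meet $\mathcal S_N$. Since $n=120$, Lemmas 2.5.3 and 2.5.4 give
$$n_0\geqslant cN^3n_1,\qquad n_0\leqslant N^C.$$

For $x\in x(\mathcal S_N)$, let $\operatorname{mult}(x)$ be the number of $\Gamma$-orbits in $\mathcal S_N$ above $x$. This function is Galois-invariant. For some power of two $M_0$, at least $n_0/(C\log N)$ of the $\Gamma$-orbits lie above the set
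$$\mathcal P=\{x\in x(\mathcal S_N)\mid M_0\leqslant\operatorname{mult}(x)<2M_0\}.$$
This set is Galois-stable. Its cardinality $P$ satisfies
$$\frac{n_0}{CM_0\log N}\leqslant P\leqslant N^C.$$

Call a $\Gamma'$-orbit *rich* if it contains at least $N$ of the $\Gamma$-orbits of $\mathcal S_N$ above $\mathcal P$. By (13), a rich orbit gives at least $N$ distinct points of $\mathcal P$. The number of points of $\mathcal P$ which come from no rich orbit is at most
$$\frac{Nn_1}{M_0}\leqslant\frac{CP\log N}{N^2}.$$
We cover each of these points by its own plaque.

By Proposition 2.4.3 ii), the $\Gamma^\sharp$-orbit of $\mathcal M$ depends only on $x(\mathcal M)$. This defines a partition of $\mathcal P$. By Proposition 2.4.3 i), each class lies in a single plaque. The remaining points of $\mathcal P$ belong to classes with at least $N$ elements, and there are at most $P/N$ such classes.

For large $N$, the set $\mathcal P$ is therefore covered by at most $2P/N$ plaques. Its points are free by Lemma 2.3.3, and have height at most $C\log N$ by Lemma 2.5.3. Theorem 1.1.2 gives
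$$N\leqslant C(\log N)^d,$$
which is false for large $N$. Hence $\mathcal L_A=\mathcal L_{A'}$. $\square$

## §3. Modular forms

**3.1.** Let $f\in\mathcal N_p$. Its coefficient field $F_f\subset\overline{\mathbb Q}$ is totally real. The associated abelian variety $A_f/\mathbb Q$ has real multiplication by $F_f$ and purely toric reduction at $p$.

In weight two, $\mathcal L(f)$ is the component of $\mathcal L_{A_f}$ at the inclusion $F_f\subset\overline{\mathbb Q}$ ([MTT], [GS]). It agrees with the invariant of Fontaine and Mazur, and hence with that of Benois [Ben, Proposition 2.2.4]. It depends only on the restriction of the $p$-adic representation $V_f$ to an open subgroup of $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$.

**3.2. Proof of Theorem A.** By the last remark, twisting does not change $\mathcal L(f)$.

Conversely, suppose that $\mathcal L(f)=\mathcal L(g)$. Let $F=F_fF_g$, and let $\sigma_0$ be its inclusion in $\overline{\mathbb Q}$. Theorem 2.1.2 applies to the varieties $A_f\otimes_{F_f}F$ and $A_g\otimes_{F_g}F$, which are defined up to isogeny. It gives an $F$-linear isogeny between them over a number field, which we may take Galois over $\mathbb Q$.

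Taking $\sigma_0$-components of the Tate modules, we see that $V_f$ and $V_g$ become isomorphic on an open normal subgroup of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. The form $f$ has no complex multiplication, since it is special at $p$. So $V_f$ is absolutely irreducible on this subgroup [Ri].

It follows that $V_g\simeq V_f\otimes\chi$ for a character $\chi$ of finite order. Comparing determinants gives $\chi^2=1$. $\square$

**3.3. Proof of Theorem B.** The first assertion is a special case of Theorem A.

By functoriality, $\mathcal L_{A_f}\in F_f\otimes\mathbb Q_p$. So $\mathcal L(f^\varrho)=\varrho(\mathcal L(f))$ for all $\varrho\in\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. If $\mathcal L(f)=0$, then every $f^\varrho$ is a quadratic twist of $f$. Hence $a_\ell(f)^2$ is fixed by all $\varrho$, for almost all $\ell$. $\square$

**Corollary 3.4.** *i) Let $p\geqslant5$, and let $f\in\mathcal N_p$ satisfy $a_p(f)=1$. Outside at most one twist class, $L_p(f,s)$ has a simple zero at $s=1$ if and only if $L(f,1)\neq0$.*

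*ii) The weight two newforms with trivial character and squarefree level divisible by $p$ have pairwise distinct $\mathcal L$-invariants. At most one of them has $\mathcal L(f)=0$, and its coefficients then lie in $\mathbb Q_p$.*

*iii) A form $f\in\mathcal N_p$ is determined up to quadratic twist by the restriction of $V_f$ to $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$.*

*Proof.* Part i) follows from (1) and Theorem B. A non-trivial quadratic twist of a form as in ii) does not have squarefree level, so ii) follows from Theorem A and the argument of 3.3. Part iii) follows from Theorem A and 3.1. $\square$

**Remark 3.5.** The value $\mathcal L=0$ is that of the Tate curve with period $p$. This curve is not defined over $\overline{\mathbb Q}$ [BDGP], so it cannot serve as the second variety in Theorem 2.1.2. This is why the argument excludes two exceptional classes but not a single one.
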